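\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Example}{Example}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bV}{\mathbf{V}}

\begin{document}

\title[Steady Boltzmann equation]
{Couette--Fourier problem for the steady Boltzmann equation with Maxwellian molecules: large boundary data and compressible Navier--Stokes limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the steady Boltzmann equation for Maxwellian molecules, with or without angular cutoff, between two diffusely reflecting plates of arbitrary temperatures and arbitrary tangential velocities. Using the triangular structure of the collision operator on polynomials, we prove that every weak solution with finite moments which satisfies the entropy inequality converges, as the Knudsen number $\eps$ tends to zero, to the local Maxwellian given by the steady compressible Navier--Stokes--Fourier system. The convergence holds in weighted $L^1$ spaces with the optimal rate $\eps$, and the laws of Newton and Fourier hold up to $O(\eps^2)$. We also construct such solutions. No smallness is required of the temperature gap, of the Mach number or of the solution.
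\end{abstract}

\maketitle

\section{Introduction}\label{S1}

This work concerns the steady Boltzmann equation between two parallel plates,
\begin{equation}\label{eq}
\left\{
\begin{aligned}
&\eps\, v_1\partial_xF=Q(F,F),\qquad 0<x<1,\ v\in\R^3,\\
&F_i(v)=J_i\,\mu_i(v)\ \text{ for } v\notin\Gamma_i,\qquad J_i=\int_{\Gamma_i}|v_1|F_i\,dv,\qquad i=0,1,\\
&\int_0^1\!\int_{\R^3}F\,dv\,dx=1,
\end{aligned}
\right.
\end{equation}
where $F=F(x,v)\ge0$, $F_i=F(i,\cdot)$, and $\eps>0$ is the Knudsen number. The sets $\Gamma_0=\{v_1<0\}$ and $\Gamma_1=\{v_1>0\}$ consist of the velocities which hit the plates, and
$$
\mu_i(v)=\frac1{2\pi T_i^2}\,e^{-\frac{|v-U_i|^2}{2T_i}},\qquad T_i>0,\quad U_i\in\{0\}\times\R^2 .
$$
We put $v_\perp=(0,v_2,v_3)$, $z=v-v_*$ and $r=(|v|^2+|v_*|^2)^{1/2}$. For Maxwellian molecules the collision operator is
$$
Q(F,F)=\int_{\R^3}\int_{\mathbb S^2}b(\cos\theta)\,(F'F'_*-FF_*)\,d\sigma\,dv_*,
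$$
$$
v'=\frac{v+v_*}2+\frac{|z|}2\sigma,\qquad v'_*=\frac{v+v_*}2-\frac{|z|}2\sigma,\qquad\cos\theta=\frac z{|z|}\cdot\sigma .
$$
Without loss of generality $b$ is even. We assume only that
\begin{equation}\label{b}
b>0\ \text{ a.e.},\qquad \lambda=\frac34\int_{\mathbb S^2}b(\cos\theta)\sin^2\theta\,d\sigma<+\infty .
\end{equation}
This allows both cutoff kernels and the true inverse fifth power force. We set
$$
[\psi]=\psi'+\psi'_*-\psi-\psi_*,\qquad \cK\psi(v,v_*)=\int_{\mathbb S^2}b\,[\psi]\,d\sigma,
$$
where the azimuthal integration is performed first, and
$$
D(F)=\frac14\iiint b\,(F'F'_*-FF_*)\log\frac{F'F'_*}{FF_*}\,d\sigma\,dv_*\,dv .
$$

\begin{definition}\label{def}
A weak solution of \eqref{eq} is a function $F\ge0$ with boundary values $F_0,F_1\ge0$, which satisfy the last two lines of \eqref{eq} and the following conditions.

(a) For all $k\ge0$, the integrals $\int_0^1\!\iint FF_*|z|^2(1+r)^k$ and $\int|v_1|(1+|v|)^kF_i$ are finite.

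(b) If $\psi\in C^2(\R^3)$ has polynomially bounded derivatives, then $\int v_1\psi F\,dv$ agrees a.e.\ with an absolutely continuous function of $x$, whose value at $x=i$ is $\int v_1\psi F_i\,dv$ and whose derivative is $\frac1{2\eps}\iint FF_*\cK\psi$. In particular
$$
P=\int v_1^2F\,dv,\qquad \mathsf S=\int v_1v_\perp F\,dv,\qquad \mathsf E=\frac12\int v_1|v|^2F\,dv
$$
do not depend on $x$, and $\int v_1F\,dv=0$.

(c) The entropy inequality holds:
$$
\frac1\eps\int_0^1D(F)\,dx+\sum_{i=0,1}\int_{\Gamma_i}|v_1|F_i\log\frac{F_i}{J_i\mu_i}\,dv
\le\frac{\mathsf E-U_1\cdot\mathsf S}{T_1}-\frac{\mathsf E-U_0\cdot\mathsf S}{T_0}.
$$
\end{definition}

No uniformity in $\eps$ is asked in (a). For classical solutions, (c) is an equality: it is the $H$-theorem, with the non-negative boundary terms of Darroz\`es and Guiraud \cite{DG}.

Let $\gamma_{u,T}(v)=(2\pi T)^{-3/2}e^{-|v-u|^2/2T}$. The Chapman--Enskog theory predicts that $F\to\bar\rho\,\gamma_{\bar u,\bar T}$ as $\eps\to0$, where $\bar u_1=0$ and
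\begin{equation}\label{NS}
\left\{
\begin{aligned}
&(\bar\rho\bar T)'=0,\qquad\Big(\frac{\bar T}\lambda\,\bar u'\Big)'=0,\qquad
\Big(\frac{15\bar T}{4\lambda}\,\bar T'+\frac{\bar T}\lambda\,\bar u\cdot\bar u'\Big)'=0,\\
&\bar u(i)=U_i,\qquad\bar T(i)=T_i,\qquad\int_0^1\bar\rho\,dx=1 .
\end{aligned}
\right.
\end{equation}
This is the steady compressible Navier--Stokes--Fourier system. It has exactly one solution with $\bar T>0$, which is computed in Section \ref{S2}.

Esposito, Lebowitz and Marra \cite{ELM1,ELM2} justified the corresponding prediction for hard spheres, with an additional external force. They construct one solution near an asymptotic expansion, provided that the temperature gap, the relative velocity of the plates and the force are sufficiently small. The later results in general domains \cite{EGKM,EGMW}, and the Couette flow for cutoff Maxwellian molecules in \cite{DLY}, also need small data; see the survey \cite{EM}. The Navier--Stokes approximation of steady shock layers is likewise a small amplitude theory \cite{CN,ABN,Wy}. For large data and cutoff kernels, Arkeryd and Nouri \cite{AN1,AN2} constructed $L^1$ solutions in a slab at fixed Knudsen number. To our knowledge, the limit $\eps\to0$ in \eqref{eq} with large boundary data has remained open for every collision kernel. We settle it for Maxwellian molecules.

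\begin{theorem}\label{main}
Assume \eqref{b}, and let $T_0,T_1>0$ and $U_0,U_1\in\{0\}\times\R^2$ be arbitrary.

1) There is $\eps_0>0$ such that \eqref{eq} has a weak solution for $0<\eps\le\eps_0$. If $b$ is bounded, it has one for every $\eps>0$.

2) For $0<\eps\le1$, every weak solution of \eqref{eq} satisfies, for all $k\ge0$,
\begin{equation}\label{conv}
\int_0^1\!\int_{\R^3}(1+|v|)^k\,\big|F-\bar\rho\,\gamma_{\bar u,\bar T}\big|\,dv\,dx\le C_k\,\eps ,
\end{equation}
and its shear stress and energy flux satisfy
\begin{equation}\label{laws}
\Big|\mathsf S+\eps\,\frac{\bar T}\lambda\,\bar u'\Big|
+\Big|\mathsf E+\eps\Big(\frac{15\bar T}{4\lambda}\,\bar T'+\frac{\bar T}\lambda\,\bar u\cdot\bar u'\Big)\Big|\le C\eps^2 .
\end{equation}
The constants depend only on $b$, $T_i$, $U_i$ and $k$.
\end{theorem}

\begin{remark}\

1) The rate in \eqref{conv} is optimal for $k\ge3$, unless $(T_0,U_0)=(T_1,U_1)$. Indeed $|\mathsf S|+|\mathsf E|$ is of exact order $\eps$ by \eqref{laws}, while these fluxes vanish for $\bar\rho\,\gamma_{\bar u,\bar T}$.

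2) The plates may move at supersonic relative speed, and $F$ is not assumed to be close to a Maxwellian. We do not prove uniqueness at fixed $\eps$, and we do not treat external forces or other interaction laws.

3) For plates at rest we obtain Fourier's law for any ratio of temperatures.
\end{remark}

\begin{Example}
If $U_0=U_1=0$, then $\bar T(x)^2=(1-x)T_0^2+xT_1^2$, and the energy flux of every weak solution is
$\frac{15}{8\lambda}(T_0^2-T_1^2)\,\eps+O(\eps^2)$.
\end{Example}

The method is taken from the work of Li and Xu \cite{LX} on the homogeneous Landau equation. There, the collision operator of Maxwellian molecules is triangular with respect to the degree. The lowest modes solve closed equations, and the others are recovered by induction, so that they need not be small. For the Boltzmann operator this algebra goes back to Maxwell and to \cite{IT,Bo}; see also \cite{GLX}. It was used in \cite{AMN} to find formal solutions of the steady moment hierarchy (see \cite{GS}). We use it twice: two low moments solve exact differential equations in the mass variable, and an induction on the degree bounds the non-equilibrium part of every moment by the entropy production. What makes this rigorous for large data is a new anisotropic inequality of Povzner type \cite{Po}, which gives moment bounds uniform in $\eps$.

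Section \ref{S2} describes the triangular structure and derives \eqref{NS} formally. Section \ref{S3} contains the uniform moment estimates. Part 2) of Theorem \ref{main} is proved in Section \ref{S4}, and part 1) in Section \ref{S5}. The computations on the collision operator are postponed to Section \ref{S6}, and the Appendix recalls three classical facts.

\section{Triangular structure and formal solution}\label{S2}

Let $f=f(v)\ge0$ be a non-zero function with finite moments. We write
$$
\rho=\int f,\qquad g=\frac f\rho,\qquad u=\int vg,\qquad\tilde v=v-u,\qquad T=\frac13\int|\tilde v|^2g,
$$
and $\gamma_g=\gamma_{u,T}$. We shall use the quantities
\begin{gather*}
\bQ_f(\psi)=\frac12\iint fg_*\,\cK\psi,\qquad \bV_f(\psi)=\frac14\iiint b\,fg_*\,[\psi]^2,\qquad d=\rho D(g),\\
M_k=\int(1+|v|)^kg,\qquad N_k=\iint fg_*\,|z|^2(1+r)^k .
\end{gather*}
We shall have no upper bound on $\rho$, and this is the reason for the factor $|z|^2$ in $N_k$. We denote by $\mathcal P_n$ the space of homogeneous polynomials of degree $n$, and we put $b_n=\min(b,n)$.

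\begin{proposition}\label{algebra}
(i) If $|\nabla^2\psi|\le1$ on the ball $\{|\xi|\le r\}$, then
$$
|\cK\psi|\le C\lambda|z|^2,\qquad\int b\,[\psi]^2d\sigma\le C\lambda|z|^4,
$$
with an absolute constant $C$.

(ii) If $\psi$ is a polynomial, then $\cK\psi$ and $\int b\,[\psi]^2d\sigma$ are polynomials in $(v,v_*)$. For $n\ge3$ there is an invertible linear map $\mathcal L_n$ of $\mathcal P_n$ such that, for $\psi\in\mathcal P_n$,
$$
\cK\psi=-\mathcal L_n\psi(v)-\mathcal L_n\psi(v_*)+\sum_{|\nu|+|\nu'|=n,\ \nu,\nu'\ne0}c_{\nu,\nu'}(\psi)\,v^\nu v_*^{\nu'} .
$$

(iii) With $\Pi=\int(\tilde v\otimes\tilde v-\frac13|\tilde v|^2I)f$, we have, also for signed $f$ with $\rho>0$,
$$
\bQ_f(v_iv_j)=-\lambda\Pi_{ij},\qquad
\bQ_f(v_1|v|^2)=-\frac{2\lambda}3\int\tilde v_1|\tilde v|^2f-2\lambda(\Pi u)_1 .
$$
\end{proposition}

The proof is given in Section \ref{S6}. The next lemma collects consequences of the form of $D$, in the spirit of \cite{BGL,DL}.

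\begin{lemma}\label{entropy}
For every polynomial $\psi$,
\begin{equation}\label{dual}
d\ge-2\bQ_f(\psi)-\bV_f(\psi),\qquad\text{hence}\qquad\bQ_f(\psi)^2\le d\,\bV_f(\psi).
\end{equation}
If $\Lambda\ge2$ and $0\le\Omega\le1$, then
\begin{equation}\label{swap}
\iiint b_1fg_*\,\Omega(v,v_*,v',v'_*)\le\Lambda\iiint b_1fg_*\,\Omega(v',v'_*,v,v_*)+\frac{8d}{\log\Lambda}.
\end{equation}
In particular, for $R>0$,
\begin{equation}\label{low}
\iint_{r\le R}fg_*|z|^2\le C\Lambda\int v_1^2f+\frac{CR^2d}{\log\Lambda}.
\end{equation}
\end{lemma}

\begin{proof}
Let $a=gg_*$ and $a'=g'g'_*$. We have
$$
(a'-a)\log\frac{a'}a\ge\frac{2(a'-a)^2}{a+a'}\ge2(a'-a)[\psi]-\frac{a+a'}2[\psi]^2 .
$$
Integrate against $\rho b_n/4$, exchange pre- and post-collisional velocities, and let $n\to\infty$. This gives the first inequality in \eqref{dual}. The second follows by optimizing over the multiples of $\psi$. The same exchange and $a\le\Lambda a'+\frac2{\log\Lambda}(a'-a)\log\frac{a'}a$ give \eqref{swap}. For \eqref{low}, take $\Omega=\mathbf 1_{r\le R}\,(v'_1-v'_{*1})^2/(2R^2)$, and use $\int b_1\sigma_1^2d\sigma\ge c$ and $\iint fg_*z_1^2\le2\int v_1^2f$.
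\end{proof}

We call a functional of $f$ \emph{negligible} if it is bounded by $C\sqrt{dN_k}$, with $C$ and $k$ independent of $f$.

\begin{proposition}\label{induction}
The product of a negligible quantity by a moment of $g$ is negligible. For every polynomial $\phi$, the quantity $\int\phi\,(f-\rho\gamma_g)\,dv$ is negligible.
\end{proposition}

\begin{proof}
Put $\varphi(t)=t^2(1+|u|+t)^k$. We claim that $N_k$ is comparable to $\int\varphi(|\tilde v|)f$. One bound follows from $|z|^2(1+r)^k\le C\varphi(|\tilde v|)+C\varphi(|\tilde v_*|)$. For the other, write
$\varphi(|\tilde v|)\le C|\tilde v|^2(1+|v|)^k+C|\tilde v|^{k+2}$, and use $|\tilde v|^j\le\int|z|^jg_*dv_*$ for $j\ge1$. Two increasing functions of $|\tilde v|$ are positively correlated under $g$, so the claim implies
$$
M_jN_k\le CN_{j+k}.
$$
This proves the first assertion. It also covers multiplication by polynomials in $(u,T)$, and so by moments of $\gamma_g$.

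We prove the second assertion by induction on the degree. By \eqref{dual} and Proposition \ref{algebra} (i), $\bQ_f(\psi)$ is negligible for each polynomial $\psi$. In degrees $0$ and $1$ the quantity is zero. In degree $2$ we have $\int v_iv_j(f-\rho\gamma_g)=-\bQ_f(v_iv_j)/\lambda$. If $\phi\in\mathcal P_n$ with $n\ge3$, let $\psi=\mathcal L_n^{-1}\phi$. Since $\bQ_{\gamma_g}(\psi)=0$,
$$
\int\phi\,(f-\rho\gamma_g)=-\bQ_f(\psi)+\frac\rho2\sum c_{\nu,\nu'}(\psi)\Big(\int v^\nu g\int v^{\nu'}g-\int v^\nu\gamma_g\int v^{\nu'}\gamma_g\Big).
$$
Here $|\nu|,|\nu'|\le n-1$, so the right hand side is negligible.
\end{proof}

Now let $F$ be a weak solution. Then $P>0$, so that $\int F\,dv>0$ a.e. We introduce the mass variable and normalize the normal stress:
$$
y=\int_0^x\!\int_{\R^3}F\,dv\,dx'\in[0,1],\qquad f(y,v)=\frac{F(x,v)}P,\qquad dx=\frac{dy}{P\rho(y)} .
$$
The quantities attached to $f(y,\cdot)$ become functions of $y$. We put $f_i=F_i/P$, $j_i=J_i/P$, $S=\mathsf S/(\eps P)$ and $E=\mathsf E/(\eps P)$. Definition \ref{def} gives $N_k\in L^1(0,1)$ and
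\begin{gather}
\eps\frac{d}{dy}\int v_1\psi f\,dv=\bQ_f(\psi),\qquad\int v_1f\,dv=0,\qquad\int v_1^2f\,dv=1,\label{weak}\\
\int_0^1d\,dy+\eps B\le\eps^2\Big(\frac{E-U_1\cdot S}{T_1}-\frac{E-U_0\cdot S}{T_0}\Big),\label{H}
\end{gather}
where $B=\sum_i\int_{\Gamma_i}|v_1|f_i\log\frac{f_i}{j_i\mu_i}\ge0$. Note that $1/\rho=\int v_1^2g$ is a moment of $g$. Conversely, such an $f$ with $1/\rho\in L^1(0,1)$ defines a weak solution of \eqref{eq}, with $P=\int_0^1dy/\rho$.

Consider the absolutely continuous functions
$$
w=\int v_1^2v_\perp f,\qquad h=\int v_1^2|v|^2f,\qquad\Theta=\frac{h-|w|^2}5=\frac15\int v_1^2|v-w|^2f .
$$
Since $u_1=0$, Proposition \ref{algebra} (iii) gives
\begin{equation}\label{prod}
\bQ_f(v_1v_\perp)=-\eps\lambda S,\qquad\bQ_f(v_1|v|^2)=-\frac{2\eps\lambda}3(2E+u\cdot S).
\end{equation}
Thus $h'=-\frac{2\lambda}3(2E+u\cdot S)$, and we have the exact equations
\begin{equation}\label{ODE}
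w'=-\lambda S,\qquad\Theta'=-\frac{4\lambda}{15}(E-w\cdot S)-\frac{2\lambda}{15}(u-w)\cdot S .
\end{equation}
At local equilibrium, $w=u$ and $\Theta=T=1/\rho$. So the formal limit solves
\begin{equation}\label{NSy}
(u^\circ)'=-\lambda S^\circ,\qquad(T^\circ)'=-\frac{4\lambda}{15}\,q,\qquad q=E^\circ-u^\circ\cdot S^\circ,
\end{equation}
where the constants $S^\circ,E^\circ$ are determined by $u^\circ(i)=U_i$, $T^\circ(i)=T_i$. Explicitly,
$$
u^\circ=(1-y)U_0+yU_1,\qquad T^\circ=(1-y)T_0+yT_1+\frac2{15}|U_1-U_0|^2\,y(1-y).
$$
The system \eqref{NSy} is \eqref{NS} written in its own mass variable. Hence, with $P^\circ=\int_0^1T^\circ$ and $X^\circ(y)=\int_0^yT^\circ/P^\circ$, the unique solution of \eqref{NS} is given by
$$
(\bar\rho,\bar u,\bar T)(X^\circ(y))=\big(P^\circ/T^\circ,\ u^\circ,\ T^\circ\big)(y),
$$
and
\begin{equation}\label{fluxes}
P^\circ S^\circ=-\frac{\bar T}\lambda\bar u',\qquad P^\circ E^\circ=-\frac{15\bar T}{4\lambda}\bar T'-\frac{\bar T}\lambda\bar u\cdot\bar u' .
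\end{equation}

\section{The uniform moment estimates}\label{S3}

The conservation laws control $\int v_1^2f$, but not the energy $\int|v|^2f$. We therefore need a Povzner inequality whose error term contains the factor $v_1^2$.

\begin{proposition}\label{povzner}
Let $k\ge4$ and $\omega_s(t)=t^k/(t^2+s^2)$. There are a positive function $A\in C^3([-1,1])$ and constants $c,C>0$ such that
$\Psi_s(v)=|v|^2\omega_s(|v|)\,A(v_1/|v|)$ satisfies, for all $s\in\R$ and $v,v_*\in\R^3$,
$$
\cK\Psi_s\le-c\,|z|^2\omega_s(r)+C\big(v_1^2\,\omega_s(|v_*|)+v_{*1}^2\,\omega_s(|v|)\big).
$$
\end{proposition}

We prove this in Section \ref{S6}. The function $\omega_s$ is increasing, $\omega_s(Kt)\le K^k\omega_s(t)$ for $K\ge1$, and direct differentiation gives
\begin{equation}\label{deriv}
|\nabla_v^2\Psi_s|+|\nabla_v\partial_s\Psi_s|\le C\omega_s(|v|).
\end{equation}

\begin{corollary}\label{drift}
There are $\kappa_0,c,C>0$ with the following property. Suppose that $\int v_1f=0$, $\int v_1^2f=1$ and $\int_{|v|\le R}f\ge1/(2R^2)$, and put $W_s=\iint fg_*|z|^2\omega_s(r)$. Then
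\begin{equation}\label{tail}
\int_{|v|\ge2R}|v|^2\omega_s(|v|)\,g\le8R^2W_s,
\end{equation}
and for $|\kappa|\le\kappa_0$,
\begin{equation}\label{lyap}
\bQ_f(\Psi_s)+\kappa\int v_1\,\partial_s\Psi_s\,f\le-cW_s+C\omega_s(R).
\end{equation}
\end{corollary}

\begin{proof}
To get \eqref{tail}, restrict $W_s$ to $|v|\le R$, $|v_*|\ge2R$, where $|z|\ge|v_*|/2$. Proposition \ref{povzner} gives $\bQ_f(\Psi_s)\le-cW_s+C\int\omega_s(|v|)g$. By \eqref{tail}, for $K\ge2$,
$$
\int\omega_s(|v|)\,g\le K^k\omega_s(R)+8K^{-2}W_s .
$$
We take $K$ large. Finally, since $\int v_1f=0$, \eqref{deriv} gives
$$
\Big|\int v_1\partial_s\Psi_sf\Big|=\frac12\Big|\iint fg_*\,z_1\big(\partial_s\Psi_s(v)-\partial_s\Psi_s(v_*)\big)\Big|\le CW_s ,
$$
and we take $\kappa_0$ small.
\end{proof}

\begin{proposition}\label{bounds}
For $0<\eps\le1$, every weak solution satisfies, for all $k\ge0$,
\begin{gather*}
\sup_y\,(|w|+h)+|S|+|E|\le C,\qquad\int_0^1d\,dy+\eps B\le C\eps^2,\\
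\int_0^1(M_k+N_k)\,dy+\sum_{i}\int|v_1|(1+|v|)^kf_i\,dv\le C_k .
\end{gather*}
\end{proposition}

\begin{proof}
The incoming part of $\int v_1^2f_i=1$ gives $j_i\le C$, so all incoming moments are bounded. By conservation of the energy flux, the total outgoing energy equals the total incoming energy. Hence
\begin{equation}\label{bdry2}
|w(i)|\le\int|v_1||v|^2f_i\le C .
\end{equation}
By \eqref{ODE}, $|S|+\sup|w|\le C$.

Let $R^2=1+2\max h$, which is finite. Then $\int_{|v|\le R}v_1^2f\ge1/2$, so Corollary \ref{drift} applies for a.e.\ $y$. Use \eqref{weak} with $\psi=\Psi_0$, and \eqref{lyap} with $\kappa=0$. The outgoing boundary terms have the good sign, and we obtain, with \eqref{tail},
\begin{equation}\label{bulk}
\int_0^1\!\iint fg_*|z|^2r^{k-2}\le CR^{k-2},\qquad\int_0^1\!\int|v|^kg\le CR^k\qquad(k\ge4).
\end{equation}
Next take $\psi=\Psi_{s(y)}$ with $s(y)=\kappa_0(y-i)/\eps$. This is allowed in \eqref{weak}: write $\Psi_{s(y)}$ as the integral of its derivative in $y$, and use Fubini's theorem. By \eqref{lyap},
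$$
\eps\frac d{dy}\int v_1\Psi_{s(y)}f\le C\omega_{s(y)}(R).
$$
The integral of the right hand side over $y\in\R$ is $C\eps R^{k-1}$. Since $s(i)=0$, we get
\begin{equation}\label{bdryk}
\int|v_1||v|^kf_i\le CR^{k-1}\qquad(k\ge4).
\end{equation}

By the Cauchy--Schwarz inequality, \eqref{bdry2} and \eqref{bdryk} with $k=4$ give $h(i)\le CR^{3/2}$. By \eqref{bulk}, $\int_0^1|u|\,dy\le CR$. Since $h'+\frac{2\lambda}3u\cdot S$ is constant,
$$
\max h\le h(0)+h(1)+C\int_0^1|u|\,dy .
$$
Thus $R^2\le CR^{3/2}$, that is, $R\le C$. The equation for $h$ now gives $|E|\le C$, and \eqref{H} gives the bound on $d$ and $B$. The remaining bounds follow from \eqref{bulk}, \eqref{bdryk} and, for the part $r\le1$ of $N_k$, from \eqref{low}.
\end{proof}

\section{The convergence to the Navier--Stokes profile}\label{S4}

\begin{proposition}\label{sharp}
For $0<\eps\le1$, every weak solution satisfies
$$
\sqrt B+|S-S^\circ|+|E-E^\circ|+\sup_y\big(|w-u^\circ|+|\Theta-T^\circ|\big)\le C\eps,
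$$
and, for every polynomial $\phi$,
\begin{equation}\label{mom}
\int_0^1\Big|\int\phi\,(g-\gamma_{u^\circ,T^\circ})\,dv\Big|\,dy\le C_\phi\,\eps .
\end{equation}
\end{proposition}

\begin{proof}
Let $\alpha=\eps+\sqrt B$. We first prove the estimates with $\alpha$ in place of $\eps$, and then show that $\alpha\le C\eps$.

\smallskip\noindent
{\bf Comparison with the formal solution.} By Proposition \ref{bounds} and the Cauchy--Schwarz inequality, a negligible quantity is $O(\eps)$ in $L^1(0,1)$. Proposition \ref{induction} with $\phi=v_1^2$, $v_1^2v_\perp$, $v_1^2|v|^2$ shows that
$$
1-\rho T,\qquad w-\rho Tu,\qquad h-\rho T(5T+|u|^2)
$$
are negligible. Since $w$ and $\Theta$ are bounded, so are $u-w$, $T-\Theta$, and $p(u,T)-p(w,\Theta)$ for any polynomial $p$.

The functions $f_i$ and $j_i\mu_i$ agree outside $\Gamma_i$, and have the same flux on $\Gamma_i$. So $\int|v_1|(\sqrt{f_i}-\sqrt{j_i\mu_i})^2\le B$. With the boundary moments of Proposition \ref{bounds}, this gives
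$$
\Big|\int v_1\phi\,(f_i-j_i\mu_i)\Big|\le C_\phi\sqrt B .
$$
Taking $\phi=v_1$, $v_1v_\perp$, $v_1|v|^2$, we find $|w(i)-U_i|+|\Theta(i)-T_i|\le C\alpha$. Now subtract \eqref{NSy} from \eqref{ODE}, and integrate first over $(0,1)$, then over $(0,y)$. We obtain
\begin{equation}\label{alpha}
|S-S^\circ|+|E-E^\circ|+\sup_y\big(|w-u^\circ|+|\Theta-T^\circ|\big)\le C\alpha .
\end{equation}
Consequently, for any polynomial $p$,
\begin{equation}\label{poly}
\int_0^1\Big(|p(u,T)-p(u^\circ,T^\circ)|+|\rho T\,p(u,T)-p(u^\circ,T^\circ)|\Big)dy\le C\alpha .
\end{equation}
The moments of $g-\gamma_g$ are negligible, because $1/\rho$ is a moment of $g$. So \eqref{mom} holds with $\alpha$ in place of $\eps$.

\smallskip\noindent
{\bf The entropy produced at the plates.} We use the Chapman--Enskog polynomial
$$
\psi(y,v)=\frac{v_1\,(v-u^\circ)\cdot S^\circ}{T^\circ}+\frac{q\,v_1\,(|v-u^\circ|^2-5T^\circ)}{5(T^\circ)^2}
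$$
and the entropy production of the limit system,
$$
\Sigma=\frac{\lambda|S^\circ|^2}{T^\circ}+\frac{4\lambda q^2}{15(T^\circ)^2}=\Big(\frac q{T^\circ}\Big)' .
$$
By \eqref{prod},
\begin{equation}\label{Qpsi}
-\frac1\eps\bQ_f(\psi)=\frac{\lambda S^\circ\cdot S}{T^\circ}+\frac{4\lambda q}{15(T^\circ)^2}\Big(E-u^\circ\cdot S+\frac12(u-u^\circ)\cdot S\Big),
\end{equation}
which equals $\Sigma+O(\alpha)$ in $L^1(0,1)$.

We claim that $\bV_f(\psi)=\Sigma+O(\alpha)$ in $L^1(0,1)$ as well. Let $f^\circ=\gamma_{u^\circ,T^\circ}/T^\circ$. A Gaussian integration shows that $f^\circ(1+t\psi)$ has density $1/T^\circ$, mean velocity $u^\circ$, shear stress $tS^\circ$ and energy flux $tE^\circ$. The computation \eqref{Qpsi} therefore gives $\bQ_{f^\circ(1+t\psi)}(\psi)=-t\Sigma$. By the symmetry of collisions, the derivative of the left hand side at $t=0$ is $-\bV_{f^\circ}(\psi)$. Hence $\bV_{f^\circ}(\psi)=\Sigma$.

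On the other hand, $\bV_f(\psi)=\rho\iint gg_*Z$, where $Z=\frac14\int b[\psi]^2d\sigma$ is a polynomial in $(v,v_*)$ whose coefficients are bounded in $y$. By Proposition \ref{induction}, we may replace $g$ by $\gamma_g$ with a negligible error. Since $Z(v,v)=0$, the polynomial $\iint\gamma_g\gamma_{g*}Z$ of $(u,T)$ is of the form $Tp(u,T)$. Here $p$ has bounded coefficients and $p(u^\circ,T^\circ)=\bV_{f^\circ}(\psi)$. The claim now follows from \eqref{poly}.

Apply \eqref{dual} to $\eps\psi$, and insert \eqref{alpha} in \eqref{H}. Since $\Sigma=(q/T^\circ)'$, we get
$$
\eps^2\int_0^1\Sigma\,dy-C\eps^2\alpha+\eps B\le\int_0^1d\,dy+\eps B\le\eps^2\int_0^1\Sigma\,dy+C\eps^2\alpha .
$$
Thus $B\le C\eps(\eps+\sqrt B)$, and $\alpha\le C\eps$.
\end{proof}

\begin{remark}\label{uniform}
Propositions \ref{bounds} and \ref{sharp} hold for the kernels $b_n$, $n$ large, with constants independent of $n$. Indeed, the coefficients in Proposition \ref{algebra} for $b_n$ converge to those for $b$. Moreover, by \eqref{deriv} and Proposition \ref{algebra} (i) applied to $b-b_n$, Proposition \ref{povzner} holds for $b_n$ with the same function $A$ when $n\ge n(k)$.
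\end{remark}

To pass from moments to the $L^1$ norm we use the following lemma, proved in Section \ref{S6}.

\begin{lemma}\label{strong}
If a probability density $g$ satisfies $T\ge1/K$ and $M_8\le K$, then
$\|\sqrt g-\sqrt{\gamma_g}\|_{L^2}^2\le C_KD(g)$.
\end{lemma}

\noindent
{\bf Proof of Theorem \ref{main}, part 2).} We may assume that $k\ge4$ is an integer. Write $\|\cdot\|_k$ for the norm of $L^1((1+|v|)^kdv)$, $\gamma^\circ=\gamma_{u^\circ,T^\circ}$, and
$$
\Delta(y)=\sum_{|\nu|\le2k}\Big|\int v^\nu(g-\gamma^\circ)\,dv\Big| .
$$
Fix a small $\Delta_0>0$. Where $\Delta\le\Delta_0$, the temperature $T$ is bounded below, and $M_{2k}$ and $1/\rho$ are bounded above. Lemma \ref{strong} and the Cauchy--Schwarz inequality then give $\|g-\gamma_g\|_k\le C\sqrt d$, while $\|\gamma_g-\gamma^\circ\|_k\le C\Delta$. Where $\Delta>\Delta_0$, we have $\|g-\gamma^\circ\|_k\le C(1+\Delta)\le C\Delta$. By Proposition \ref{bounds} and \eqref{mom},
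\begin{equation}\label{L1y}
\int_0^1\Big(\|g-\gamma^\circ\|_k+\Big|\frac1\rho-T^\circ\Big|\Big)dy\le C\eps .
\end{equation}
Hence $|P-P^\circ|\le C\eps$, and \eqref{laws} follows from Proposition \ref{sharp} and \eqref{fluxes}.

Since $\iint(1+|v|)^kF=\int_0^1M_k\,dy\le C$, it is enough to prove \eqref{conv} for small $\eps$. Then $P\ge P^\circ/2$, and $X(y)=\int_0^y(P\rho)^{-1}$ satisfies $\sup|X-X^\circ|\le C\eps$. The left hand side of \eqref{conv} equals
$$
\int_0^1\Big\|g(y)-\frac1{P\rho(y)}\,(\bar\rho\,\gamma_{\bar u,\bar T})(X(y))\Big\|_k\,dy .
$$
By smoothness of the profile, $(\bar\rho\,\gamma_{\bar u,\bar T})(X(y))=P^\circ\gamma^\circ/T^\circ+O(\eps)$ in the norm $\|\cdot\|_k$, uniformly in $y$. So \eqref{conv} follows from \eqref{L1y}. \qed

\section{The existence of weak solutions}\label{S5}

In this section $\eps$ is fixed, and the constants may depend on it. As in \cite{AN1,AN2}, compactness comes from the entropy production. The following lemma is proved in Section \ref{S6}.

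\begin{lemma}\label{compact}
Let $D$ and $d$ be computed with any kernel larger than or equal to $b_1$.

1) The probability densities with $T\ge1/K$ and $M_4+D(g)\le K$ form a relatively weakly compact subset of $L^1(\R^3)$.

2) If $N_4+d\le K$ and $\int|\tilde v|^4f\ge1/K$, then $\rho\le C_K$.
\end{lemma}

\begin{proposition}\label{stab}
Let $f^n\ge0$ have boundary values $f^n_i$ which satisfy the diffuse reflection condition. Compute $\bQ_{f^n}$ and $d^n$ with the kernel $b_n$. Let $0\le\tau_n(y)\le1$ with $\tau_n\to0$ a.e. Assume that $\int v_1f^n=0$ and $\int v_1^2f^n=1$ up to the boundary, that $\int|v-u^n|^4f^n\ge c>0$ a.e., that
$$
\eps\frac d{dy}\int v_1\psi f^n-(1-\tau_n)\bQ_{f^n}(\psi)\to0\quad\text{in }L^1(0,1),\qquad\psi\in C^2_c(\R^3),
$$
and that for every $k$,
$$
\sup_n\Big\{\int_0^1(1-\tau_n)(M^n_k+N^n_k+d^n)\,dy+B^n+\sum_i\int|v_1|(1+|v|)^kf^n_i\Big\}<\infty .
$$
Then there is a solution $f$ of \eqref{weak} with diffuse reflection, such that $M_k,N_k\in L^1(0,1)$ for all $k$. Along a subsequence, all moments of $|v_1|f_i^n$ converge to those of $|v_1|f_i$, and
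$$
\int_0^1d\,dy+\eps B\le\liminf\Big(\int_0^1(1-\tau_n)d^n\,dy+\eps B^n\Big).
$$
\end{proposition}

\begin{proof}
We extract subsequences freely. The boundary values converge weakly in $L^1(|v_1|(1+|v|)^kdv)$ for all $k$, and $B$ is lower semicontinuous by convexity. By \eqref{low},
$$
N_k^n\le C(1+R)^k\Big(\Lambda+\frac{R^2d^n}{\log\Lambda}\Big)+\frac{N^n_{k+1}}R ,
$$
so $(1-\tau_n)N^n_k$ is equi-integrable on $(0,1)$. By Ascoli's theorem, $\int v_1\psi f^n\,dv$ converges uniformly in $y$, for $\psi$ in a countable dense subset of $C^2_c$.

Let $Y_n=M_4^n+N_4^n+d^n$. By Fatou's lemma, $\liminf Y_n(y)<\infty$ for a.e.\ $y$. Along any subsequence on which $Y_n(y)$ is bounded, $\rho^n(y)$ is bounded by Lemma \ref{compact} 2). Since $3T^n\ge1/\rho^n$ and $D(g^n)\le M^n_2d^n$, part 1) shows that $f^n(y)$ is relatively weakly compact in $L^1$. The limit $f(y)$ does not depend on the subsequence, because the limits of $\int v_1\psi f^n(y)$ determine it. Since $\limsup|\{Y_n>K\}|\le C/K$, we conclude that $f^n(y)\to f(y)$ narrowly, in measure with respect to $y$. After a further extraction this holds for a.e.\ $y$.

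By Fatou's lemma, $M_k,N_k\in L^1(0,1)$. In $(1-\tau_n)\bQ_{f^n}(\psi)$ we may replace $b_n$ by $b$, by Proposition \ref{algebra} (i). The region $r\ge R$ contributes $O(1/R)$ in $L^1(0,1)$. The remaining part, cut off continuously, converges a.e.\ and is equi-integrable. This gives the equation in \eqref{weak} for $\psi\in C_c^2$, and then for all $\psi$ by truncation. The two normalizations hold at the boundary, hence everywhere.

Finally, for fixed $m$ and a.e.\ $y$, the measures $b_mf^ng^n_*\,d\sigma\,dv_*dv$ converge narrowly, and so do their images under the collision map. Relative entropy is jointly lower semicontinuous. Letting $m\to\infty$, we get $d\le\liminf d^n$ a.e., and we conclude by Fatou's lemma.
\end{proof}

\noindent
{\bf Proof of Theorem \ref{main}, part 1).} Suppose first that $b$ is bounded. Changing $\eps$, we may assume $\int b\,d\sigma=1$, so that $Q(g,g)=Q^+(g,g)-g$. Let $\gamma=\gamma_{0,1}$ and $H(g)=\int g\log(g/\gamma)$.

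\smallskip\noindent
{\bf The approximate problem.} For $\delta=1/n$, we solve
\begin{equation}\label{approx}
\eps v_1\partial_yf+f=\mathcal G(f):=(1-\tau)\rho\,Q^+(g,g)+\tau\rho\gamma,\qquad\tau=\min(1,\delta M_2)\ge\delta,
\end{equation}
with diffuse reflection, and with $\mathcal G(0)=0$. Consider the triples $(G,j_0,j_1)\ge0$ with $\iint G\,dv\,dy+\eps(j_0+j_1)=1$. Let $f$ solve $\eps v_1\partial_yf+f=G$ with incoming data $j_i\mu_i$, and let $\hat\jmath_i$ be its outgoing mass fluxes. The map
$$
(G,j_0,j_1)\mapsto(\mathcal G(f),\hat\jmath_0,\hat\jmath_1)
$$
preserves the normalization. Let $\ell(t)=t\log t-t+1$ and $\mathcal H(f)=\iint\gamma\,\ell(f/\gamma)\,dv\,dy$. Duhamel's formula and Jensen's inequality give
$$
\sup_y\int|v_1|f\le\frac1\eps,\qquad\iint|v|^kf\le\iint|v|^kG+C_k,\qquad\mathcal H(f)\le\mathcal H(G)+C .
$$

For even $k\ge2$, the inequalities $|v'|^k+|v'_*|^k\le r^k$ and $(1-\tau)M_2\le1/\delta$ give
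$$
\int|v|^k\mathcal G(f)\le(1-\delta)\int|v|^kf+\frac{C_k}\delta\int(1+|v|^{k-2})f .
$$
Next, $H(Q^+(g,g))\le H(g)$, as in \cite{Vi}. Indeed, averaging over $\sigma$ decreases the entropy of $g\otimes g$ relative to $\gamma\otimes\gamma$, both marginals of the average are $Q^+(g,g)$, and relative entropy is superadditive. Also
$$
\mathcal H(f)=\int_0^1\big(\ell(\rho)+\rho H(g)\big)dy,\qquad
H(g)\ge-\rho\int|v_1|g-\log\int e^{-\rho|v_1|}\gamma\ge\log\rho-C .
$$
Hence $\int\rho H(g)\,dy\ge\frac12\mathcal H(f)-C$, and by convexity $\mathcal H(\mathcal G(f))\le(1-\frac\delta2)\mathcal H(f)+C$.

We can therefore choose constants $K$ and $K_2,K_4,\dots$, successively, such that the convex set defined by $\mathcal H(G)\le K$ and $\iint|v|^kG\le K_k$ is non-empty and invariant. It is weakly compact in $L^1\times\R^2$, and metrizable. If a sequence converges weakly in this set, the averages $\int\phi f\,dv$ converge in $L^1(0,1)$ for each polynomially bounded $\phi$. This follows from Duhamel's formula on $\{|v_1|\ge\eta,\ |v|\le1/\eta\}$, and from equi-integrability and the moment bounds elsewhere. Along a subsequence, $f(y)$ converges narrowly, together with its moments, for a.e.\ $y$. It follows that $\mathcal G(f)$ converges weakly to the expected limit. The Schauder--Tychonoff theorem gives a non-zero solution of \eqref{approx}.

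\smallskip\noindent
{\bf Bounds independent of $\delta$.} For this solution $\int v_1f=0$, and $\int v_1^2f$ is constant. Since \eqref{approx} is homogeneous of degree one, we normalize this constant to $1$. Then $j_i\le C$. Duhamel's formula at $y=0$ and the energy balance give
$$
j_1+\int_0^1\tau\rho\,dy\le Cj_0,\qquad\sum_i\int|v_1||v|^2f_i\le Cj_0 .
$$
By the Cauchy--Schwarz inequality, $1=\int v_1^2f_0\le Cj_0$. Hence $f\ge c\,\mu_0e^{-1/(\eps v_1)}$ for $v_1>0$. It follows that $\int|\tilde v|^4f\ge c$, and that Corollary \ref{drift} applies with a fixed $R$.

Multiply \eqref{approx} by $\log(f/\gamma)$, and integrate in $y$, then in $v$. This is justified because $f\log f$ is integrable and $G\log f\le G\log G+f$, where $G=\mathcal G(f)$. We get
\begin{multline}\label{Hn}
\int_0^1\big((1-\tau)d+\tau\rho H(g)\big)dy+\eps B\\
\le\eps^2\Big(\frac{E(1)-U_1\cdot S(1)}{T_1}-\frac{E(0)-U_0\cdot S(0)}{T_0}+E(0)-E(1)\Big)\le C,
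\end{multline}
where $S$ and $E$ now depend on $y$. Testing \eqref{approx} with $\Psi_0$, and using \eqref{lyap}, \eqref{tail} and \eqref{low}, we bound $\int(1-\tau)(M_k+N_k)\,dy$ and all the boundary moments.

Testing the variational formula for $H$ with $|v|^2/4$ and with $-\rho v_1^2$ gives $H(g)\ge cM_2-C$ and $H(g)\ge\frac12\log\rho-1$. So $\tau\rho\le C_K\delta$ where $H(g)\le K$, and by \eqref{Hn},
$$
\int_0^1\tau\rho\,dy\le C_K\delta+C/K .
$$
Thus $\tau\rho\to0$ in $L^1$ as $\delta\to0$. Since $\rho\ge c$, also $\tau\to0$ a.e.\ along a subsequence. Proposition \ref{stab} gives a solution of \eqref{weak}. For this solution $S$ and $E$ are constant, so \eqref{Hn} becomes \eqref{H} in the limit. As $1/\rho\le M_2\in L^1$, we obtain a weak solution of \eqref{eq}.

\smallskip\noindent
{\bf Removing the cutoff.} For general $b$, let $f^n$ be the solutions just constructed for $b_n$. By Remark \ref{uniform}, they satisfy the bounds of Proposition \ref{stab} with $\tau_n=0$. Moreover, for $\eps\le\eps_0$ and $n$ large, Proposition \ref{sharp} gives
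$$
\int|v-u^n|^4f^n\ge\int v_1^2|v-u^n|^2f^n\ge5\Theta^n\ge\min(T_0,T_1).
$$
A second application of Proposition \ref{stab} completes the proof of Theorem \ref{main}. \qed

\section{The computations on the collision operator}\label{S6}

\noindent
{\bf Proof of Proposition \ref{algebra}.} Put $m=(v+v_*)/2$, $\hat z=z/|z|$ and, for $|\xi|\le1$,
$$
\Xi(\xi)=|z|^{-2}\Big(\psi\big(m+\tfrac{|z|}2\xi\big)+\psi\big(m-\tfrac{|z|}2\xi\big)-2\psi(m)\Big).
$$
This function is even, it vanishes at $0$, and
\begin{equation}\label{Xi}
[\psi]=|z|^2\big(\Xi(\sigma)-\Xi(\hat z)\big),\qquad
\nabla^2\Xi(\xi)=\frac14\sum_\pm\nabla^2\psi\big(m\pm\tfrac{|z|}2\xi\big).
\end{equation}
By evenness we may take $\theta\le\pi/2$. Then $|\sigma-\hat z|\le C\sin\theta$, and the azimuthal mean of $\sigma-\hat z$ is $(\cos\theta-1)\hat z$. If $\varphi$ is the azimuthal angle and $|\nabla^2\psi|\le1$, Taylor's formula gives
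\begin{equation}\label{azim}
|[\psi]|\le C|z|^2\sin\theta,\qquad\Big|\int_0^{2\pi}[\psi]\,d\varphi\Big|\le C|z|^2\sin^2\theta .
\end{equation}
This proves (i).

If $\psi$ is a polynomial, then $\Phi=\psi(m+z/2)+\psi(m-z/2)$ is an even polynomial in $z$. It is a sum of terms $|z|^{2j}Y_l(z)$, with $Y_l$ a harmonic polynomial of even degree $l$ whose coefficients are polynomials in $m$. By the Funk--Hecke formula, the map $\Phi\mapsto\int b\,(\Phi'-\Phi)\,d\sigma$ multiplies such a term by the finite number $-\int b\,(1-P_l(\cos\theta))\,d\sigma$, where $P_l$ is the Legendre polynomial. So $\cK\psi$ is a symmetric polynomial, homogeneous of degree $n$ if $\psi\in\mathcal P_n$. The identity $[\psi]^2=(\Phi'^2-\Phi^2)-2\Phi(\Phi'-\Phi)$ shows that $\int b[\psi]^2d\sigma$ is a polynomial too.

Define $\mathcal L_n\psi(v)=-\cK\psi(v,0)$. When $v_*=0$, we have $|v'|=|v|\cos\frac\theta2$ and $|v'_*|=|v|\sin\frac\theta2$. At a maximum point of $|\psi|$ on $\mathbb S^2$,
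$$
|\mathcal L_n\psi|\ge\max_{\mathbb S^2}|\psi|\int b\,\Big(1-\cos^n\frac\theta2-\sin^n\frac\theta2\Big)d\sigma .
$$
The integral is positive for $n\ge3$, which proves (ii).

If $\deg\psi\le3$, then $\Phi=2\psi(m)+\frac14\nabla^2\psi(m):z\otimes z$. Since $\int b(1-P_2)\,d\sigma=2\lambda$,
$$
\cK(v_iv_j)=-\lambda\Big(z_iz_j-\frac{|z|^2}3\delta_{ij}\Big),\qquad
\cK(v_1|v|^2)=-2\lambda\Big(z_1\,m\cdot z-\frac{m_1|z|^2}3\Big).
$$
Write $m=u+\tilde m$. Then (iii) follows from $\iint gg_*\,z\otimes z=2\int\tilde v\otimes\tilde v\,g$ and
$$
\iint gg_*\,z_1\,\tilde m\cdot z=\iint gg_*\,\tilde m_1|z|^2=\int\tilde v_1|\tilde v|^2g . \eqno\qed
$$

\medskip\noindent
{\bf Proof of Proposition \ref{povzner}.} By homogeneity in $(v,v_*,s)$, we may assume $r=1$. Let
$$
\beta(v)=\frac{(1+s^2)|v|^{k+2}}{|v|^2+s^2},\qquad\psi=\beta\,A(v_1/|v|)=(1+s^2)\Psi_s .
$$
All the estimates below are uniform in $s$. On the unit ball $|v|^{k+2}\le\beta\le|v|^k$, and for fixed $A$ the functions $\psi$ are bounded in $C^3(\{|v|\le2\})$. We claim that it suffices to find $A$ and $c>0$ such that
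\begin{align}
\cK\psi&\le-c&&\text{if }v_*=0,\label{I}\\
\cK\psi&\le-c|z|^2&&\text{if }v_1=v_{*1}=0.\label{II}
\end{align}
Indeed, write $\hat z=Oe_1$ with a rotation $O$. By \eqref{Xi} and \eqref{azim}, $|z|^{-2}\cK\psi$ is a fixed linear functional of $\Xi\circ O$, bounded for the $C^2$ norm. Since $\psi\in C^3$, it is a bounded Lipschitz function of $(m,|z|,\hat z)$. So \eqref{I} and \eqref{II} give $\eta>0$ such that $\cK\psi\le-\frac c2|z|^2$ whenever
$$
\min(|v|,|v_*|)\le\eta\qquad\text{or}\qquad|v_1|+|v_{*1}|\le\eta|z| .
$$
In the remaining region, $|\cK\psi|+|z|^2\le C(v_1^2+v_{*1}^2)$, and both $\omega_s(|v|)$ and $\omega_s(|v_*|)$ are at least $\eta^k\omega_s(1)$. This proves the claim.

For the radial function $\beta$ we have $|\cK\beta|\le C_1|z|^2$ and
$$
\cK\beta(v,0)\le\int b\,\Big(\cos^4\frac\theta2+\sin^4\frac\theta2-1\Big)d\sigma=-\frac{2\lambda}3 .
$$
Both $\beta+\beta_*$ and $\beta'+\beta'_*$ lie in $[a,1]$, where $a=2^{-1-k/2}$. For $0<\delta<1$, set
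$$
\chi_\delta(v)=\Big(1-\frac{v_1^2}{\delta^2|v|^2}\Big)_+^4 .
$$
If $v_1=v_{*1}=0$, then $\beta(1-\chi_\delta)$ vanishes at $v$ and $v_*$, and $v'_1=-v'_{*1}=|z|\sigma_1/2$ with $\sigma_1=\sin\theta\cos\varphi$. Hence, for such pairs,
\begin{equation}\label{plane}
\cK\big(\beta(1-\chi_\delta)\big)\ge a\int b\,\min\Big(1,\frac{|z|^2\sigma_1^2}{4\delta^2}\Big)d\sigma .
\end{equation}

\smallskip\noindent
{\it The case $\int b\,d\sigma<\infty$.} Normalize $\int b\,d\sigma=1$, and take $\psi=\beta(1+K\chi_\delta)$ with $K=4/a$. The set of $\sigma$ for which $|v'_1|\le\delta$ or $|v'_{*1}|\le\delta$ has area at most $C\delta/|z|$. So, for any $z_0>0$, the gain part of $\cK(\beta\chi_\delta)$ tends to $0$ as $\delta\to0$, uniformly for $|z|\ge z_0$. For small $\delta$ this gives \eqref{I}. It also gives, for $v_1=v_{*1}=0$ and $|z|\ge z_0$,
$$
\cK\psi\le2-Ka=-2\le-|z|^2 .
$$
For $|z|\le z_0$ and $2\delta\le z_0$, write $\psi=(1+K)\beta-K\beta(1-\chi_\delta)$. By \eqref{plane} and $\int b\sigma_1^2d\sigma=2\lambda/3$,
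$$
\cK\psi\le\Big((1+K)C_1-\frac{8\lambda}{3z_0^2}\Big)|z|^2 .
$$
We choose first $z_0$, then $\delta$, small enough, and \eqref{II} follows.

\smallskip\noindent
{\it The case $\int b\,d\sigma=\infty$.} Let $I(\delta)=\int b\min(1,\delta^{-2}\sin^2\theta)\,d\sigma$, which tends to $+\infty$ as $\delta\to0$, and let $e_\delta=\beta(1-\chi_\delta)/I(\delta)$. These functions have three properties, with $C_2$ and $c_2$ independent of $\delta$.

(1) $|\cK e_\delta|\le C_2$. This follows from \eqref{azim}, since on the unit ball $\beta(1-\chi_\delta)$ is bounded by $1$ and its Hessian by $C\delta^{-2}$.

(2) $\cK e_\delta\ge c_2|z|^2$ if $v_1=v_{*1}=0$. This follows from \eqref{plane}.

(3) For each $\zeta>0$, $\cK e_\delta(v,0)\to0$ as $\delta\to0$, uniformly for $|v_1|\ge\zeta$. Indeed, if $\delta\le\zeta/4$ and $\sin\theta\le c\zeta$, then $\chi_\delta$ vanishes at $v$ and at one of $v',v'_*$, while $\beta\le\sin^4\theta$ at the other. Thus $0\le\cK(\beta\chi_\delta)(v,0)\le C_\zeta$.

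Set $\zeta_0=1$. Given $\zeta_{j-1}$, use (3) to choose $\delta_j$ with $I(\delta_j)\ge2^j$ and $|\cK e_{\delta_j}(v,0)|\le2^{-j}$ for $|v_1|\ge\zeta_{j-1}$. Then use (2) and continuity to choose $0<\zeta_j<\zeta_{j-1}$ with $\cK e_{\delta_j}(v,0)\ge0$ for $|v_1|\le\zeta_j$. A given $|v_1|$ lies in at most one interval $(\zeta_j,\zeta_{j-1})$. So, for every $J$,
$$
\sum_{j=1}^J\cK e_{\delta_j}(v,0)\ge-C_2-1 .
$$
Take $\psi=\beta-t\sum_{j\le J}e_{\delta_j}$, where $0<t\le1/2$ satisfies $t(C_2+1)\le\lambda/3$, and $Jtc_2\ge C_1+1$. Then $1/2\le A\le1$, and both \eqref{I} and \eqref{II} hold. \qed

\medskip\noindent
{\bf Proof of Lemma \ref{compact}.} 1) We use the regularity of the iterated gain term, as in \cite{Ab}. For every $v$, we have $\int|z|^2g_*\ge3/K$ and $\int|z|^4g_*\le C(\int|z|^2g_*)^2$. By the Paley--Zygmund inequality, there is $t=t(K)>0$ with $\int_{|z|\ge t}g_*\,dv_*\ge t$. Define a measure $\mathfrak n$ by
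$$
\mathfrak n(\phi)=\iiint_{|z|\ge t}gg_*\,\phi(v')\,d\sigma\,dv_*dv .
$$
By \eqref{swap}, for all Borel functions $0\le\phi\le1$ and all $\Lambda\ge2$,
\begin{equation}\label{dom}
\int\phi g\le C\Lambda\,\mathfrak n(\phi)+C/\log\Lambda .
\end{equation}
The uniform measure on a sphere projects to the uniform measure on a diameter. So every one-dimensional projection of $\mathfrak n$ has density at most $4\pi/t$.

Let $\mathcal O\subset\R^3$ be a Borel set, and $\phi_v(v_*)=\frac1{4\pi}\int\mathbf 1_{\mathcal O}(v')\,d\sigma$. We parametrize $v'=v+((v_*-v)\cdot e)e$ by $e\in\mathbb S^2$, so that $d\sigma$ becomes $2|\hat z\cdot e|\,de$. Then
$$
\mathfrak n(\phi_v)\le C\int_{\mathbb S^2}\int_\R\mathbf 1_{\mathcal O}(v+se)\,ds\,de\le C\int_{\mathcal O}\frac{d\xi}{|\xi-v|^2}\le C|\mathcal O|^{1/3}.
$$
Also $\mathfrak n(\mathbf 1_{\mathcal O})\le4\pi\sup_v\int\phi_v\,g$. Using \eqref{dom} twice, we obtain
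$$
\int_{\mathcal O}g\le C\Lambda\Big(\Lambda'|\mathcal O|^{1/3}+\frac1{\log\Lambda'}\Big)+\frac C{\log\Lambda}\qquad(\Lambda,\Lambda'\ge2).
$$
The family is therefore equi-integrable. It is tight, and the Dunford--Pettis theorem applies.

2) We have $\int(|\tilde v|^2+|\tilde v|^6)f\le CK$. By H\"older's inequality, there is $t=t(K)>0$ with $\int_{|\tilde v|\ge t}f\ge t$. Also $\int_{|\tilde v|\ge t/8}f\le C$. Apply \eqref{swap} to the indicator function of
$$
|v-u|\ge t,\qquad|v_*-u|\le t/8,\qquad\pi/3\le\theta\le2\pi/3 .
$$
For these collisions $|v'-v_*|,|v'_*-v_*|\ge|z|/2$, and so $|v'-u|,|v'_*-u|\ge t/8$. We get
$$
ct\Big(1-\frac C\rho\Big)\le\frac{C\Lambda}\rho+\frac{8K}{\log\Lambda},
$$
which bounds $\rho$ once $\Lambda$ is fixed large enough. \qed

\medskip\noindent
{\bf Proof of Lemma \ref{strong}.} We may replace $b$ by $b_1$. Since $D$ is invariant under translations and mass preserving dilations, we may also assume $\gamma_g=\gamma=\gamma_{0,1}$. Write $\sqrt g=\sqrt\gamma(1+\phi)$, and let $\|\cdot\|$ be the norm of $L^2(\gamma\,dv)$. We have
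$$
D(g)\ge\iiint b\,\big(\sqrt{g'g'_*}-\sqrt{gg_*}\big)^2=\iiint b\,\gamma\gamma_*\big([\phi]+\phi'\phi'_*-\phi\phi_*\big)^2 .
$$
By the spectral gap recalled in the Appendix, $\|\phi-\mathbf P\phi\|\le C\sqrt{D(g)}+C\|\phi\|^2$. For $p\in\{1,v_j,|v|^2\}$ we have $\int p(g-\gamma)=0$, so that
$$
2\Big|\int p\phi\gamma\Big|=\Big|\int p\phi^2\gamma\Big|\le\|\phi\|^{3/2}\Big(\int p^4(g+\gamma)\Big)^{1/4}\le C\|\phi\|^{3/2}.
$$
Thus $\|\mathbf P\phi\|\le C\|\phi\|^{3/2}$, and the lemma holds when $\|\phi\|$ is small.

Since $\|\phi\|^2\le2$, it remains to show that $D(g_n)\to0$ implies $g_n\to\gamma$ in $L^1$. By Lemma \ref{compact}, the sequence $g_n$ is uniformly approximated in $L^1$ by its truncations $\min(g_n,R)\mathbf 1_{|v|\le R}$. The regularity of the gain term then shows that $Q^+(g_n,g_n)$ is relatively compact in $L^1$. So is $g_n$, because $\|Q(g_n,g_n)\|_{L^1}\le C\sqrt{D(g_n)}$. Any limit has $D=0$ by Fatou's lemma, and has the mass, momentum and energy of $\gamma$. It is therefore equal to $\gamma$. \qed

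\section{Appendix}

We state the classical results used in the proof of Lemma \ref{strong}. Here $b$ is bounded and positive a.e., and $\gamma=\gamma_{0,1}$.

\smallskip\noindent
{\bf Equilibria} (see \cite{CIP}). A probability density $g$ with finite energy and $D(g)=0$ is a Maxwellian.

\smallskip\noindent
{\bf Spectral gap} (see \cite{Bo,CIP}). Let $\mathbf P$ be the orthogonal projection of $L^2(\gamma\,dv)$ onto the span of $1,v_1,v_2,v_3,|v|^2$. There is $c>0$ such that
$$
\iiint b\,\gamma\gamma_*[\phi]^2\ge c\,\|\phi-\mathbf P\phi\|^2_{L^2(\gamma\,dv)} .
$$

\smallskip\noindent
{\bf Regularity of the gain term} (Lions \cite{Li}, in the form of \cite{BD}). If $g$ ranges over a bounded set of $L^2(\R^3)$ and is supported in a fixed ball, then $Q^+(g,g)$ is bounded in $H^1(\R^3)$ and supported in a fixed ball.

\begin{thebibliography}{99}

\bibitem{Ab} F. Abrahamsson, Strong $L^1$ convergence to equilibrium without entropy conditions for the Boltzmann equation. Comm. Partial Differential Equations 24 (1999), 1501--1535.

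\bibitem{ABN} D. Albritton, J. Bedrossian, M. Novack, Kinetic shock profiles for the Landau equation. Ars Inveniendi Analytica (2026), Paper No. 1.

\bibitem{AN1} L. Arkeryd, A. Nouri, The stationary Boltzmann equation in the slab with given weighted mass for hard and soft forces. Ann. Scuola Norm. Sup. Pisa 27 (1998), 533--556.

\bibitem{AN2} L. Arkeryd, A. Nouri, $L^1$ solutions to the stationary Boltzmann equation in a slab. Ann. Fac. Sci. Toulouse Math. 9 (2000), 375--413.

\bibitem{AMN} E. S. Asmolov, N. K. Makashev, V. I. Nosik, Heat transfer between plane parallel plates in a gas of Maxwellian molecules. Sov. Phys. Dokl. 24 (1979), 892--894.

\bibitem{BGL} C. Bardos, F. Golse, C. D. Levermore, Fluid dynamic limits of kinetic equations II. Comm. Pure Appl. Math. 46 (1993), 667--753.

\bibitem{Bo} A. V. Bobylev, The theory of the nonlinear spatially uniform Boltzmann equation for Maxwell molecules. Soviet Sci. Rev. C 7 (1988), 111--233.

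\bibitem{BD} F. Bouchut, L. Desvillettes, A proof of the smoothing properties of the positive part of Boltzmann's kernel. Rev. Mat. Iberoamericana 14 (1998), 47--61.

\bibitem{CN} R. E. Caflisch, B. Nicolaenko, Shock profile solutions of the Boltzmann equation. Comm. Math. Phys. 86 (1982), 161--194.

\bibitem{CIP} C. Cercignani, R. Illner, M. Pulvirenti, The Mathematical Theory of Dilute Gases. Springer, 1994.

\bibitem{DG} J.-S. Darroz\`es, J.-P. Guiraud, G\'en\'eralisation formelle du th\'eor\`eme $H$ en pr\'esence de parois. C. R. Acad. Sci. Paris A 262 (1966), 1368--1371.

\bibitem{DL} R. J. DiPerna, P.-L. Lions, On the Cauchy problem for Boltzmann equations: global existence and weak stability. Ann. of Math. 130 (1989), 321--366.

\bibitem{DLY} R. Duan, S. Liu, T. Yang, The Boltzmann equation for plane Couette flow. J. Eur. Math. Soc. 27 (2025).

\bibitem{EGKM} R. Esposito, Y. Guo, C. Kim, R. Marra, Stationary solutions to the Boltzmann equation in the hydrodynamic limit. Ann. PDE 4 (2018), Paper No. 1.

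\bibitem{EGMW} R. Esposito, Y. Guo, R. Marra, L. Wu, Ghost effect from Boltzmann theory. arXiv preprint, 2023.

\bibitem{ELM1} R. Esposito, J. L. Lebowitz, R. Marra, Hydrodynamic limit of the stationary Boltzmann equation in a slab. Comm. Math. Phys. 160 (1994), 49--80.

\bibitem{ELM2} R. Esposito, J. L. Lebowitz, R. Marra, The Navier--Stokes limit of stationary solutions of the nonlinear Boltzmann equation. J. Stat. Phys. 78 (1995), 389--412.

\bibitem{EM} R. Esposito, R. Marra, Stationary non equilibrium states in kinetic theory. J. Stat. Phys. 180 (2020), 773--809.

\bibitem{GS} V. Garz\'o, A. Santos, Kinetic Theory of Gases in Shear Flows. Kluwer, 2003.

\bibitem{GLX} L. Glangetas, H.-G. Li, C.-J. Xu, Sharp regularity properties for the non-cutoff spatially homogeneous Boltzmann equation. Kinet. Relat. Models 9 (2016), 299--371.

\bibitem{IT} E. Ikenberry, C. Truesdell, On the pressures and the flux of energy in a gas according to Maxwell's kinetic theory I. J. Rational Mech. Anal. 5 (1956), 1--54.

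\bibitem{LX} H.-G. Li, C.-J. Xu, Cauchy problem for the spatially homogeneous Landau equation with Shubin class initial datum and Gelfand--Shilov smoothing effect. arXiv preprint, August 2017.

\bibitem{Li} P.-L. Lions, Compactness in Boltzmann's equation via Fourier integral operators and applications I. J. Math. Kyoto Univ. 34 (1994), 391--427.

\bibitem{Po} A. Ya. Povzner, On the Boltzmann equation in the kinetic theory of gases. Mat. Sb. 58 (1962), 65--86.

\bibitem{Vi} C. Villani, Fisher information estimates for Boltzmann's collision operator. J. Math. Pures Appl. 77 (1998), 821--837.

\bibitem{Wy} D. Wynter, Shock profiles for the non-cutoff Boltzmann equation with hard potentials. arXiv:2411.00971.

\end{thebibliography}

\end{document}
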